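\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[width=17cm,height=24cm]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\lep}{\lessapprox}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\wick}[1]{{:}#1{:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{White noise solutions with random frequencies for the\\ periodic fractional Korteweg--de~Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a global flow preserving white noise for the periodic equation $\partial_tu=\partial_x(|\partial_x|^\alpha u+u^2)$ with $7/6<\alpha<2$. No integrable structure is used. For $\alpha<3/2$ the problem is quasilinear: the frequency of the $k$-th mode receives a random correction, which we compute, with fluctuations of size $|k|^{3/2-\alpha}$. The solutions are limits of Galerkin approximations, do not depend on the cutoff, and satisfy the equation without counterterms.\\[0.3cm]
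\textbf{Keywords:} dispersive equations; white noise; invariant measures; normal forms.
\end{abstract}

Our subject is the fractional KdV equation, also called the dispersion generalized Benjamin--Ono equation,
\begin{equation}\label{eq:main}
\partial_tu=\partial_x\big(|\partial_x|^\alpha u+u^2\big),\qquad (t,x)\in\RR\times\TT,\quad \TT=\RR/2\pi\mathbb Z .
\end{equation}
The unknown $u=\sum_{k\ne0}u_ke^{ikx}$ is real, and the initial condition is distributed according to \emph{white noise} $\mu$: the $u_k$, $k>0$, are independent standard complex Gaussians. The $L^2$ conservation law suggests that $\mu$ is invariant. The difficulty is to define the dynamics, since the data lie in $H^s$ only for $s<-1/2$.

For KdV ($\alpha=2$), Gubinelli~\cite{Gub} constructed rough solutions in the Fourier--Lebesgue spaces $\FF L^{s,p}$, $s>\max(-1/p,-1/2)$. This range stops just short of white noise. He proposed KdV as a test case for a low-regularity theory of dispersive equations with polynomial nonlinearity. Quastel--Valk\'o~\cite{QV} proved that KdV preserves $\mu$ by using complete integrability~\cite{KT}, and Oh~\cite{Oh} gave a perturbative proof. See also~\cite{OQV,KMV}, and~\cite{CGLLO} for irregularly modulated dispersion. For the Benjamin--Ono equation ($\alpha=1$), integrability gives well-posedness for $s>-1/2$~\cite{GKT}. Much less is known for $1<\alpha<2$. The well-posedness results of Molinet--Vento~\cite{MV} and Schippa~\cite{Sch} do not go below $L^2$, and we know of no published construction of white noise dynamics for any such $\alpha$.

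Fix a real even $\sigma\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and let $S_\Lambda$ be the Fourier multiplier $\sigma(k/\Lambda)$. Denote by $\Phi^\Lambda_t$ the flow of the Galerkin approximation
\begin{equation}\label{eq:gal}
\partial_tu=\partial_x\big(|\partial_x|^\alpha u+S_\Lambda(S_\Lambda u)^2\big).
\end{equation}
The space $\FF L^{-\eps,\infty}$ has norm $\sup_k|k|^{-\eps}|u_k|$, and we put $\omega(k)=k|k|^\alpha$.

\begin{theorem}\label{th:main}
Let $7/6<\alpha<2$. There are measurable maps $\Phi_t$, $t\in\RR$, independent of $\sigma$, with the following properties. Let $u(0)$ have law $\mu$, put $u(t)=\Phi_tu(0)$, and let $T,\eps>0$.
\begin{enumerate}
\item[(i)] As $\Lambda\to\infty$, $\Phi_t^\Lambda u(0)\to u(t)$ in probability in $C([-T,T];\FF L^{-\eps,\infty})$.
\item[(ii)] Each $\Phi_t$ preserves $\mu$, and $\Phi_t\Phi_s=\Phi_{t+s}$ $\mu$-almost everywhere.
\item[(iii)] For every $k$, in probability and uniformly for $|t|\le T$,
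$$u_k(t)=u_k(0)+i\omega(k)\int_0^tu_k\,dt'+\lim_{n\to\infty}ik\int_0^t\big((S_nu)^2\big)_k\,dt' .$$
\end{enumerate}
\end{theorem}

We can also describe the solutions at high frequency. For $k,j>0$ let
\begin{equation}\label{eq:c}
c(k,j)=2\sum_\pm\frac{k\pm j}{\omega(k)\pm\omega(j)-\omega(k\pm j)},\qquad
\nu_k(u)=2k\sum_{j>0}c(k,j)|u_j|^2,
\end{equation}
where $c$ is extended by continuity to $k=j$.

\begin{theorem}\label{th:freq}
There is $\delta>0$ such that, almost surely, for every $T$,
$$\sup_{|t|\le T}\ \sup_{k>0}\ k^{\delta}\,\big|u_k(t)-e^{it(\omega(k)+\nu_k(u(0)))}u_k(0)\big|<\infty .$$
The variance of $\nu_k$ is comparable to $k^{3-2\alpha}$ for large $k$. If $\alpha<3/2$ and $t\neq0$, then $\mathbb E[u_k(t)\overline{u_k(0)}]\to0$ as $k\to\infty$.
\end{theorem}

Thus for $\alpha<3/2$ the solution is not a perturbation of a linear wave with any deterministic dispersion relation. Random phases also occur in the work of Oh--Tzvetkov--Wang~\cite{OTW} on the fourth order NLS, where each phase depends on one mode. Here each phase depends on all the modes, and the matrix $kc(k,j)$ has norm about $N^{2-\alpha}$ at frequencies of size $N$. For KdV the two terms in $c$ cancel off the diagonal, so this obstruction is absent.

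This large matrix acts as a shear: it turns changes of the actions $|u_k|^2$ into changes of the phases. It is harmless if the rest of the nonlinearity carries little $L^2$ mass across any frequency threshold. We obtain this property from a normal form, and then prove stability in a norm adapted to the shear.

Several of our tools are borrowed. Integrating non-resonant terms in time is the mechanism of~\cite{Gub,BIT}. We do it by a continuous change of variables, as in Treschev's continuous averaging~\cite{Tre}, removing the fastest oscillations first, as in the flow equations of~\cite{GW,Weg}. Using an invariant measure to turn fixed-time estimates into dynamical ones goes back to Bourgain~\cite{Bou} and, for the linearized flow, to~\cite{Cru,AF}.

The range $1<\alpha\le7/6$ is left open, and we do not claim that $7/6$ is optimal. Uniqueness is asserted only in the sense of (i). Changing the variance of $\mu$ amounts to changing the coefficient of $u^2$ and does not affect the proofs.

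\paragraph{Plan.} Sect.~\ref{sec:form} introduces the norms and the normal form. In Sect.~\ref{sec:sol} we prove the stability estimate and deduce both theorems. The multilinear estimates are postponed to the two appendices.

\paragraph{Notations.} Put $a=\alpha-1\in(1/6,1)$. The constants $\delta>0$ (small) and $C$ (large) may change from line to line. As exponents they depend only on $\alpha$. All estimates are uniform in $\Lambda$. We write $A\lep B$ if $A\les_\eta K^\eta B$ for every $\eta>0$, where $K$ is the largest frequency involved. A quantity is \emph{small} if it is $\les K^{-\delta}$. The letters $N,K,D,J,L$ denote dyadic numbers unless stated otherwise. Finally $|w|^2=\sum|k|^{-1}|w_k|^2$ is the $H^{-1/2}$ norm of a vector $w$, and $I_k=|u_k|^2$.

\section{Formulation of the problem}\label{sec:form}

The Hamiltonian vector field of a function $F$ is $(X_F)_k=ik\,\partial F/\partial u_{-k}$. We also regard it as a derivation, so that $X_FG=-X_GF$. Eq.~\eqref{eq:gal} has Hamiltonian $H=H_2+H_3$, where
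$$H_2=\sum_{k>0}k^\alpha I_k,\qquad H_3=\frac13\sum_{k_1+k_2+k_3=0}\ \prod_{i=1}^3\sigma(k_i/\Lambda)u_{k_i}.$$
Apart from $H_2$, which rotates each mode, all our Hamiltonians are real, smooth, translation invariant functions of the modes $|k|\le2\Lambda$. Their flows preserve the volume and the $L^2$ norm of these modes. Hence they are global and preserve $\mu$, whether or not $H_2$ is added.

\subsection{Resonances}

A \emph{tuple} $\kk=(k_1,\dots,k_m)$ is a list of nonzero integers, called legs, with sum zero. Put $u_\kk=\prod u_{k_i}$ and
$$\Omega(\kk)=\sum_i\omega(k_i),\qquad N(\kk)=\max_i|k_i|,\qquad D(\kk)=1+\max_i\min\big(|k_i|,N(\kk)-|k_i|\big).$$
Then $X_{H_2}u_\kk=i\Omega(\kk)u_\kk$. We say that $\kk$ has \emph{type} $(N,D)$ if $N(\kk)\in[N,2N)$ and $D(\kk)\in[D,2D)$. Every leg is then within $O(D)$ of $0$ (a \emph{low} leg) or of $\pm N(\kk)$ (a \emph{top} leg).

For $m=4$ consider the pair sums $x=k_1+k_2$, $y=k_1+k_3$, $z=k_1+k_4$. The legs have the form $(\pm x\pm y\pm z)/2$. So the largest pair sum has size $N$, and the middle one has size $\gtrsim D(\kk)-1$. Denote by $\ell$ the modulus of the smallest one. Then $\ell\les D$. Moreover $2|\Omega|$ is the integral of $\omega'''(s_1+s_2+s_3)\gtrsim N^{\alpha-2}$ over the centred box with sides $|x|,|y|,|z|$. Setting $k_4=0$ covers the case $m=3$, and we get
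\begin{equation}\label{eq:res}
|\Omega|\gtrsim N^\alpha\min_i|k_i|\quad(m=3),\qquad |\Omega|\gtrsim N^{\alpha-2}|xyz|\gtrsim N^a\ell D\quad(m=4).
\end{equation}
In particular the only resonant quartic monomials are the $I_kI_j$. We also note that
\begin{equation}\label{eq:soft}
\text{if $m=4$ and some leg is $\ll D$, then $\ell\gtrsim D$.}
\end{equation}
Indeed, otherwise a second leg is $\ll D$ and the other two are opposite up to an error $\ll D$, which contradicts the definition of $D(\kk)$.

\subsection{Block norms}

A translation invariant polynomial has a Wick expansion $\sum_\kk h(\kk)\wick{u_\kk}$ with respect to $\mu$, with symmetric kernel $h$. Its \emph{pieces} are the parts with given degree and type. All degrees below are bounded in terms of $\alpha$. A \emph{block} is the set of tuples of type $(N,D)$ for which $N(\kk)$ lies in a given interval of length $D$. For a piece of type $(N,D)$ define
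$$\|h\|^2=\sup_{\mathcal B}N^2\sum_{\kk\in\mathcal B}|h(\kk)|^2,\qquad
\|h\|_\flat^2=\sup_{\mathcal B,S,p}N^2\min(|p|,D)\sum_{\kk\in\mathcal B,\ k_S=p}|h(\kk)|^2 .$$
Here $\mathcal B$ is a block, $S$ is a set of indices and $k_S=\sum_{i\in S}k_i$. For a polynomial we add the norms of its pieces. Summing over the values of the largest leg gives $\|h\|\les\|h\|_\flat$. A piece is covered by $O(N/D)$ blocks, and $O(1)$ blocks suffice once $k_S=p$ is fixed with $|p|\gg D$. Therefore
\begin{equation}\label{eq:tot}
\sum_\kk|h|^2\les\frac{\|h\|^2}{ND},\qquad p^2\sum_{k_S=p}|h|^2\les\frac{|p|\,\|h\|_\flat^2}{ND}.
\end{equation}

\begin{lemma}\label{lem:br}
If $f,g$ are pieces of types $(N_1,D_1)$ and $(N_2,D_2)$, then
$$\|X_fg\|^2\lep\|f\|^2\|g\|_\flat^2\Big(\frac1{D_1}+\frac{\mathbf 1_{N_2\les N_1}}{D_2}\Big).$$
\end{lemma}

Let $A_\kappa=\sum_{0<k\le\kappa}I_k$ and $Y_\kappa=X_{A_\kappa}$, so that $Y_\kappa(u)_k=iku_k\mathbf 1_{|k|\le\kappa}$. The function $Y_\kappa F=-X_FA_\kappa$ is the flux of mass across $\kappa$ under the flow of $F$. The stability estimate will use the function
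\begin{multline*}
\LL F=|X_F|+\sup_k|(X_F)_k|+|dX_F|_{H^{-1/2}\to H^{-1/2}}\\
+\sup_\kappa|Y_\kappa F|+\sup_\kappa\kappa^{-1/2}|X_{Y_\kappa F}|+\sup_{\kappa,\kappa'}(\kappa\kappa')^{-1/2}|Y_\kappa Y_{\kappa'}F| .
\end{multline*}

\begin{lemma}\label{lem:mom}
For every piece $F$ and every $q<\infty$ we have $\|\LL F\|_{L^q(\mu)}\lep_q\|F\|$.
\end{lemma}

The lemmas of this section are proved in Appendix~\ref{app:A}.

\subsection{The integrable part}

Let $c_\Lambda(k,j)$ be given by~\eqref{eq:c}, with each term multiplied by $[\sigma(k/\Lambda)\sigma(j/\Lambda)\sigma((k\pm j)/\Lambda)]^2$. Let $\gamma$ be its mixed forward difference in $k$ and $j$. Summation by parts gives
$$Z:=\sum_{k,j>0}c_\Lambda(k,j)I_kI_j=\sum_{\kappa,\kappa'>0}\gamma(\kappa,\kappa')A_\kappa A_{\kappa'} .$$

\begin{lemma}\label{lem:c}
With $K=\max(k,j)$ we have $|c_\Lambda|+j|\partial_jc_\Lambda|\les K^{-\alpha}$. Moreover $\sum|\gamma(\kappa,\kappa')|(\kappa\kappa')^{1/2}\les1$, and $k^\alpha c(k,j)\to2(\alpha-2)/(\alpha+1)$ as $j/k\to0$.
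\end{lemma}

\subsection{Normal form equations}

Fix a smooth even function $\theta$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\la\ge1$ consider the following multipliers on Wick kernels:
$$\Theta_3=\theta\Big(\frac\Omega\la\Big),\qquad\Theta_4=\theta\Big(\frac\Omega{4\la}\Big),\qquad\Theta_5=\theta\Big(\frac{\Omega}{10\max(\la,\la_*)}\Big),$$
where $\la_*=N^aD^{2/3}$ on tuples of type $(N,D)$. Define successively, for $m=3,4,5$,
$$P_m^\la=\Theta_mG_m^\la,\qquad\chi_m^\la=(i\Omega)^{-1}(\la\partial_\la\Theta_m)G_m^\la,$$
where
$$G_3^\la=H_3,\qquad G_4^\la=\int_\la^\infty X_{\chi_3^\tau}P_3^\tau\,\frac{d\tau}\tau,\qquad G_5^\la=\int_\la^\infty\big(X_{\chi_3^\tau}P_4^\tau+X_{\chi_4^\tau}P_3^\tau\big)\frac{d\tau}\tau .$$
Put $P^\la=H_2+\sum_mP_m^\la$ and $\chi^\la=\sum_m\chi_m^\la$. For large $\la$ we have $P^\la=H$ and $\chi^\la=0$. The two integrands are supported in $|\Omega|\le4\tau$ and $|\Omega|\le10\tau$ respectively. Since $X_\chi H_2=-i\Omega\chi$, we obtain
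\begin{equation}\label{eq:flow}
\la\partial_\la P^\la+X_{\chi^\la}P^\la=E^\la:=X_{\chi_3}P_5+X_{\chi_4}(P_4+P_5)+X_{\chi_5}(P_3+P_4+P_5),
\end{equation}
with all terms taken at $\la$. The next lemma contains the cancellations between high and low frequencies that we need.

\begin{lemma}\label{lem:ker}
On tuples of type $(N,D)$ the following bounds hold, uniformly in $\la$.
\begin{enumerate}
\item[(a)] Write $G_4^\la=\sum g(\kk)u_\kk$ with $g$ symmetric. The formula for $g$ makes sense for real legs $|k_i|\ge1$, and $|g|\lep N^{-\alpha}$. If $|k_1+k_2|\ll|k_1|$ and $|k_1+k_3|,|k_1+k_4|\gtrsim D$, then $|(\partial_1-\partial_2)g|\lep N^{-\alpha}D^{-1}$.
\item[(b)] The Wick kernel of $G_5^\la$ is $\lep(ND)^{-\alpha}$ in degree five and $\lep N^{-\alpha}D^{-a}$ in degree three. No other degree occurs.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:count}
Let $\la\ge1$. The number of five-tuples with $|\Omega|\les\la$ in a block of type $(N,J)$ is $\lep J^3(1+\la N^{-\alpha})$. If $\la\gtrsim N^aJ^{2/3}$ it is $\lep\la J^{2-a}$. If one leg is fixed it is $\lep J^2+\la J^{1-a}$.
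\end{lemma}

These lemmas imply the following proposition, proved in Appendix~\ref{app:B}. It is the source of the restriction $\alpha>7/6$.

\begin{proposition}\label{prop:nf}
\begin{enumerate}
\item[(a)] $\chi^\la$ depends only on modes $|k|\les\la^{1/a}$, and its Wick kernel satisfies
$$\|\chi^\la\|_\flat+\sup_p|p|\sum_{\kk:\,k_1=p}|\chi^\la(\kk)|\les\la^{-\delta}.$$
\item[(b)] $E^\la=\sum_{K\gtrsim\la^{1/3}}E_K^\la$, where $E_K^\la$ depends on modes $|k|\les K$ and $\|E_K^\la\|\les K^{-\delta}$.
\item[(c)] $P^\la=H_2+Z+\sum_KF_K^\la$, where $F_K^\la$ depends on modes $|k|\les K$ and $\|F_K^\la\|\les\la^CK^{-\delta}$.
\end{enumerate}
As $\Lambda\to\infty$, the coefficients of $\chi^\la$, $E_K^\la$ and $F_K^\la$ have limits independent of $\sigma$.
\end{proposition}

\section{White noise solutions}\label{sec:sol}

Fix a sufficiently small $\eps>0$ and a large number $r$. Put
$$B_r=\{v:|v_k|\le r|k|^\eps\text{ for all }k\},\qquad\la_0=r^{C_0},$$
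with $C_0$ large. For $\la\ge\la_0$ let $\Gamma_\la$ solve $\la\partial_\la\Gamma_\la=X_{\chi^\la}\circ\Gamma_\la$ with $\Gamma_{\la_0}=\mathrm{Id}$, and put $\Gamma=\Gamma_\infty$. These maps are symplectic and preserve $\mu$.

By Prop.~\ref{prop:nf}(a), on $B_{2r}$ every component of $X_{\chi^\la}$ is $\les r^4\la^{C\eps-\delta}\le\la^{-\delta/2}$. The same bound holds for the norm of $dX_{\chi^\la}$ on $\FF L^{-\eps,\infty}$. It also holds on $H^{-1/2}$, by Schur's test with weights $|p|^{-1/2}$ for the symmetric matrix $|pq|^{1/2}\partial_{u_p}\partial_{u_q}\chi^\la$. Consequently, for $\la'\ge\la$, the map $\Gamma_{\la'}\Gamma_\la^{-1}$ and its inverse have the following properties on $B_{r+1}$:
\begin{equation}\label{eq:Gamma}
\begin{gathered}
\text{they move the $k$-th mode by }O(\max(\la,|k|)^{-\delta}),\\
\text{and their differentials have norm at most $2$ on $\FF L^{-\eps,\infty}$ and on $H^{-1/2}$.}
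\end{gathered}
\end{equation}
By Gronwall's lemma and dominated convergence, $\Gamma$ and $\Gamma^{-1}$ converge uniformly on $B_r$ as $\Lambda\to\infty$.

\subsection{The transformed Hamiltonian}

\begin{lemma}\label{lem:R}
We have $H\circ\Gamma=H_2+Z+\sum_KR_K$, where $R_K$ depends on modes $|k|\les K^C$ and converges in $C^2_{\rm loc}$ as $\Lambda\to\infty$, to a limit independent of $\sigma$. There are functions $p_K$ of the same modes, Lipschitz on $B_r$ with constant $(rK)^C$, such that
$$\LL R_K\le p_K\ \text{ on }B_r,\qquad\|p_K\|_{L^q(\mu)}\les_qr^CK^{-\delta}\quad(q<\infty).$$
\end{lemma}

\begin{proof}
By~\eqref{eq:flow}, $H\circ\Gamma=P^{\la_0}+\int_{\la_0}^\infty E^\la\circ\Gamma_\la\,d\la/\la$. So we take
$$R_K=F_K^{\la_0}+\int E_K^\la\circ\Gamma_\la\,\frac{d\la}\la,$$
where only $\la_0\le\la\les K^3$ contributes. The first assertions follow from Prop.~\ref{prop:nf}.

We claim that for any of our Hamiltonians $G$
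\begin{equation}\label{eq:crude}
\LL(G\circ\Gamma_\tau)\le\tau^C(\LL G)\circ\Gamma_\tau\quad\text{on }B_r .
\end{equation}
The map $\Gamma_\tau$ involves only the modes $|k|\le n_\tau=C\tau^{1/a}$, and its first two derivatives on $B_r$ are at most $\tau^C$. The chain rule therefore handles the first three terms of $\LL$. If $\kappa\ge n_\tau$, translation invariance gives $Y_\kappa(G\circ\Gamma_\tau)=(Y_\kappa G)\circ\Gamma_\tau$. If $\kappa<n_\tau$, then $Y_\kappa$ is a linear vector field of size at most $\tau^C$ in the modes $|k|\le n_\tau$. Applying it costs one ordinary derivative of $G\circ\Gamma_\tau$, or of $(Y_{\kappa'}G)\circ\Gamma_\tau$ with $\kappa'\ge n_\tau$. The derivatives which arise are controlled by $|X_G|$, $|dX_G|$ and $|X_{Y_{\kappa'}G}|$. This proves~\eqref{eq:crude}.

Now iterate $n$ times the identity $G\circ\Gamma_\la=G+\int_{\la_0}^\la(X_{\chi^\tau}G)\circ\Gamma_\tau\,d\tau/\tau$. This writes $E_K^\la\circ\Gamma_\la$ as a sum of integrals, over $\la>\tau_1>\dots>\tau_i>\la_0$, of the polynomials
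$$X_{\chi^{\tau_i}}\cdots X_{\chi^{\tau_1}}E_K^\la,\qquad0\le i\le n .$$
Only the last of them is composed with a map, namely $\Gamma_{\tau_n}$. By Lemma~\ref{lem:br} their norms are $\les K^{-\delta}(\tau_1\cdots\tau_i)^{-\delta}$. Since $\tau_n$ is the smallest parameter, a fixed large $n$ absorbs the loss $\tau_n^C$ in~\eqref{eq:crude}.

Let $p_K$ be the resulting upper bound for $\LL R_K$. Its moments are given by Lemma~\ref{lem:mom} and the invariance of $\mu$ under $\Gamma_\tau$. It is an integral of norms of polynomial maps with coefficients at most $(rK)^C$, some of them composed with $\Gamma_\tau$. This gives the Lipschitz bound.
\end{proof}

\subsection{Stability in the presence of the shear}

For $M\ge1$ and $\rho\in[0,1]$ put
$$H^\rho=H_2+Z+R^\rho,\qquad R^\rho=\sum_{K\le M}R_K+\rho R_{>M},\qquad R_{>M}=\sum_{K>M}R_K .$$
Let $v(t,\rho)$ be the trajectory of $H^\rho$ starting from $\Gamma^{-1}u(0)$. Then $\Phi_t^\Lambda u(0)=\Gamma v(t,1)$. For \emph{every} $(t,\rho)$ the law of $v(t,\rho)$ is $\mu$. We consider $t\ge0$, negative times being identical.

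Let $\mathcal G$ be the set of $v\in B_r$ such that $p_K(v)\le r^{C+1}K^{-\delta/2}$ for all $K$, with $C,\delta$ as in Lemma~\ref{lem:R}. On $\mathcal G$ we have $\LL R^\rho\les r^C$ and $\LL R_{>M}\les r^CM^{-\delta}$, with new constants.

\begin{lemma}\label{lem:stab}
If $t\le T$ and $v(t',\rho)\in\mathcal G$ for $0\le t'\le t$, then $|\partial_\rho v_k(t,\rho)|\les_{r,T}|k|M^{-\delta}$.
\end{lemma}

\begin{proof}
Put $w=\partial_\rho v$ and $y_\kappa=dA_\kappa(w)$. Then $\dot w=dX_{H^\rho}w+X_{R_{>M}}$ and $w(0)=0$. We have
$$dX_{H_2+Z}\,w=\mathsf Bw+2\sum_{\kappa,\kappa'}\gamma(\kappa,\kappa')\,y_{\kappa'}Y_\kappa(v),$$
where $\mathsf B$ is diagonal and imaginary. The second term is the shear. We remove it by setting
$$\dot\xi_\kappa=2\sum_{\kappa'}\gamma(\kappa,\kappa')y_{\kappa'},\qquad\xi_\kappa(0)=0,\qquad\tilde w=w-\sum_\kappa\xi_\kappa Y_\kappa(v).$$
Note that $dA_\kappa(Y_{\kappa'})=0$ and $Y_\kappa(H_2+Z)=0$, and that $dX_FY_\kappa-dY_\kappa X_F=X_{Y_\kappa F}$. These identities give
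$$\partial_t\tilde w=\mathsf B\tilde w+dX_{R^\rho}\tilde w+\sum_\kappa\xi_\kappa X_{Y_\kappa R^\rho}+X_{R_{>M}} .$$
Differentiating $\partial_tA_\kappa(v)=-Y_\kappa R^\rho(v)$ in $\rho$ gives
$$\dot y_\kappa=-d(Y_\kappa R^\rho)\tilde w-\sum_{\kappa'}\xi_{\kappa'}Y_{\kappa'}Y_\kappa R^\rho-Y_\kappa R_{>M}.$$
Consider
$$e=|\tilde w|+\sum_\kappa\kappa^{1/2}|\xi_\kappa|+\sup_\kappa\kappa^{-1/2}|y_\kappa| .$$
Since $|dF(\tilde w)|\le|X_F||\tilde w|$, the three equations and Lemma~\ref{lem:c} imply
$$\dot e\les(1+\LL R^\rho)\,e+\LL R_{>M}.$$
Hence $e\les_{r,T}M^{-\delta}$. Finally $|w_k|\le|k|^{1/2}(1+|v_k|)\,e$.
\end{proof}

\begin{lemma}\label{lem:good}
If $M\ge M_0(r,T)$, then with probability at least $1-C_T/r$ we have $v(t,\rho)\in\mathcal G$ for all $(t,\rho)\in[0,T]\times[0,1]$.
\end{lemma}

\begin{proof}
The set $\mathcal G$ is defined by constraints $f\le1$, where $f=p_Kr^{-C-1}K^{\delta/2}$, or $f=|v_k|/(r|k|^\eps)$ with $|k|\sim K$. In both cases $\mu(f>1/2)\les_q(rK)^{-q}$ for every $q$.

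Suppose that $v\in\mathcal G$ on a rectangle $[0,sT]\times[0,s]$. There $|\partial_tv_k|\les(r|k|)^C$ by the equation, and $|\partial_\rho v_k|\le|k|$ by Lemma~\ref{lem:stab} if $M_0$ is large. So $f(v(t,\rho))$ is Lipschitz on the rectangle with constant $(rK)^C$.

To each $f$ attach a grid of mesh $(rK)^{-C}/8$ in $[0,T]\times[0,1]$, containing the origin. By a union bound, with probability at least $1-C_T/r$ every $f$ is at most $1/2$ at all points of its grid. On this event every $f$ is at most $3/4$ on any rectangle as above. For fixed $\Lambda$ only finitely many of the functions $f(v(t,\rho))$ are nonconstant. Hence the set of admissible $s\in[0,1]$ contains $0$ and is open and closed.
\end{proof}

\subsection{Convergence of the Galerkin approximations}

\begin{proof}[Proof of Theorem~\ref{th:main}(i),(ii)]
Fix $r$ and $M$, and let $u(0)\in B_{r-1}$. For $\rho=0$ the actions $I_j$ with $j\gg M^C$ are conserved. The remaining modes solve an ODE of fixed dimension, in which the conserved actions enter through the sums $\sum_jc_\Lambda(k,j)I_j$. As $\Lambda\to\infty$ these sums converge, by Lemma~\ref{lem:c} and dominated convergence. The initial condition and the vector field converge too. So these modes converge uniformly on $[0,T]$, and then so does each higher mode, which only rotates. The limits do not depend on $\sigma$.

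On the event of Lemma~\ref{lem:good}, integration in $\rho$ gives
$$\sup_{t\le T}|v_k(t,1)-v_k(t,0)|\les_{r,T}|k|M^{-\delta}.$$
By~\eqref{eq:Gamma}, $\Gamma$ is approximated on $B_r$, uniformly in $\Lambda$, by the maps $\Gamma_\la$. These are Lipschitz and involve finitely many modes. So the maps $\Gamma$ are equicontinuous on $B_r$ for the product topology, and we know that they converge.

Now compare two cutoffs $(\sigma,\Lambda)$ and $(\sigma',\Lambda')$. Let first $\Lambda,\Lambda'\to\infty$, then $M\to\infty$, then $r\to\infty$. We find that each mode of $\Phi_t^\Lambda u(0)$ is Cauchy in probability in $C([0,T])$, with a limit independent of $\sigma$. The trajectories stay in $B_{r+1}$ with probability at least $1-C_T/r$. Hence the convergence holds in $C([0,T];\FF L^{-2\eps,\infty})$, and $\eps$ is arbitrarily small.

The invariance of $\mu$ passes to the limit. The isometries $F\mapsto F\circ\Phi_t^\Lambda$ of $L^2(\mu)$ converge on bounded continuous cylindrical functions, hence strongly. So the group law passes to the limit as well.
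\end{proof}

\subsection{The renormalized frequencies}

\begin{proof}[Proof of Theorem~\ref{th:freq}]
Let $v=v(\cdot,1)$, and work on the event of Lemma~\ref{lem:good}. Define $\nu_k^\Lambda$ by~\eqref{eq:c} with $c_\Lambda$ in place of $c$. Only the terms $R_K$ with $K^C\gtrsim k$ act on the mode $k$, so
$$\dot v_k=i\big(\omega(k)+\nu_k^\Lambda(v)\big)v_k+O_r(k^{-\delta}).$$
Summation by parts and Lemma~\ref{lem:c} give
$$|\nu_k^\Lambda(v)-\nu_k^\Lambda(v')|\les k^{-a}\log(2k)\,\sup_\kappa|A_\kappa(v)-A_\kappa(v')| .$$
We have $|\partial_tA_\kappa(v)|\le\LL R^1\les_r1$. Also
$$\sup_\kappa|A_\kappa(u(0))-A_\kappa(v(0))|\le\int_{\la_0}^\infty\LL\chi^\la(\Gamma_\la v(0))\,\frac{d\la}\la,$$
and the right hand side has bounded expectation by Lemma~\ref{lem:mom}. Together with~\eqref{eq:Gamma}, this shows that the supremum in the theorem, formed with $\Phi^\Lambda$ and $\nu^\Lambda$, is bounded in probability uniformly in $\Lambda$. We pass to the limit for finitely many $k$ at a time.

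Write $\nu_k=\sum_jb_jI_j$. The $I_j$ are independent exponential variables, so $\operatorname{Var}\nu_k=\sum b_j^2$. By Lemma~\ref{lem:c} this is comparable to $k^{3-2\alpha}$ for large $k$. Finally
$$|\mathbb E[e^{it\nu_k}I_k]|\le\prod_j(1+t^2b_j^2)^{-1/2}\le(1+t^2\operatorname{Var}\nu_k)^{-1/2},$$
and the last assertion follows by uniform integrability.
\end{proof}

\subsection{The nonlinear term}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
Fix $k\ne0$. Constants may now depend on $k,r,T$. For $|k|\ll n\le\Lambda$, the difference $((S_\Lambda u)^2)_k-((S_nu)^2)_k$ is a sum over $N\gtrsim n$ of terms
$$O=\sum_j\varphi(j)u_ju_{k-j}.$$
Here $\varphi(j)=\varphi(k-j)$ is supported in $|j|\sim N$, and $|\varphi|+N|\varphi'|\les1$. Let $u(t)=\Phi_t^\Lambda u(0)$. By (i) and the equation~\eqref{eq:gal}, it is enough to prove that $\sup_{t\le T}|\int_0^tO(u)|$, restricted to the event of Lemma~\ref{lem:good}, has expectation $\les N^{-\delta}$.

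Let $W$ be the quadratic form with $X_{H_2}W=O$. Then $N^\alpha W$ has the same form as $O$. Take $\la=N^\alpha\ge\la_0$ and put $u^\tau=\Gamma_\tau v(\cdot,1)$, which has law $\mu$ at each time. By~\eqref{eq:flow}, $u^\la$ is a trajectory of the Hamiltonian $P^\la+\int_\la^\infty E^\tau\circ\Gamma_\tau\Gamma_\la^{-1}\,d\tau/\tau$. Hence
$$O(u)=\partial_t[W(u^\la)]-(X_{P^\la-H_2}W)(u^\la)+\int_\la^\infty\Big[(X_{\chi^\tau}O)(u^\tau)-(X_{E^\tau\circ\Gamma_\tau\Gamma_\la^{-1}}W)(u^\la)\Big]\frac{d\tau}\tau .$$
On $B_{r+1}$, both $W$ and the $H^{1/2}$ norm of its gradient are $\les N^{C\eps-a}$. This disposes of the first term. It also disposes of the term with $E^\tau$, by~\eqref{eq:Gamma} and the bound $\mathbb E|X_{E^\tau}|\les\tau^{-\delta}$.

We estimate the other terms in $L^2(\mu)$, using bounds from the appendices. Let $F$ be a piece of type $(K,D)$. Only $K\gtrsim N$ matters, and~\eqref{eq:wick}, \eqref{eq:tot} and the Cauchy--Schwarz inequality give
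$$\|X_FO\|_{L^2(\mu)}^2\les N^2\|F\|_\flat^2/(KD).$$
For a piece of $\chi_4^\tau$ this is $\lep N^2K^{-1-3a}\tau^{-1}$ by~\eqref{eq:V4}. For a piece of $\chi_5^\tau$ it is $\lep N^2K^{-2a}\tau^{-2}$ by~\eqref{eq:Q}. Both are $\lep K^{-2a}$, since $\tau\ge N^\alpha$.

The kernel of $\chi_3^\tau$ is $f/\tau$, with $f$ as in~\eqref{eq:f}. The cubic polynomial $X_{\chi_3^\tau}O$ has terms $p\,f(k_1,k_2)\varphi(p)\tau^{-1}u_{k_1}u_{k_2}u_{k-p}$, where $p=k_1+k_2$. We claim that its symmetrized coefficients are $\les K^{-\alpha}$, where $K$ is the largest frequency. If $|k_1|,|k_2|\gtrsim N$ this follows from~\eqref{eq:res}. If one leg $l$ is $\ll N$, the two ways of attaching it add up to
$$\tau^{-1}\big[(x+l)f(x,l)\varphi(x+l)-(x-k)f(x-k,l)\varphi(x)\big]=O(|l|/\tau)=O(N^{-\alpha}).$$
There are $O(KN)$ monomials at scale $K$, and $O(K)$ of them contain a factor $I_j$. So their sum has $L^2(\mu)$ norm $\les K^{-a}$.

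In all three cases $K\gtrsim\max(N,\tau^{1/3})$, so summing in $K$ and integrating in $\tau$ gives $N^{-\delta}$. Let $Z^\la$ be the resonant part of $P_4^\la$. Since $\la=N^\alpha$, the same bounds apply to $X_{P^\la-H_2-Z^\la}W$. Finally~\eqref{eq:beta}, with $|x-y|=|k|$, gives $|X_{Z^\la}W|\les N^{C\eps-a}$ on $B_{r+1}$.
\end{proof}

\appendix
\section{Estimates for some kernels}\label{app:A}

We use two standard facts about Gaussian polynomials~\cite{Jan}. All $L^q(\mu)$ norms, $q<\infty$, of a Hilbert space valued polynomial of bounded degree are comparable. The product of two Wick monomials is the sum over all contractions between them. By the second fact and symmetry, $X_fg$ is a linear combination of Wick polynomials with kernels
\begin{equation}\label{eq:wick}
o(A,B)=\sum_Sp\,f(A,S)\,g(-S,B).
\end{equation}
Here $A,B,S$ are nonempty lists of legs, and $p$ is the sum of the contracted legs $S$. The coefficients of the combination depend only on the degrees.

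\subsection{Proof of Lemma~\ref{lem:br}}

Let $\|f\|=\|g\|_\flat=1$ and fix an output block of type $(N_0,D_0)$. By the Cauchy--Schwarz inequality it is enough to bound
$$\Sigma=N_0^2\sum_pp^2\Big(\sum_{k_S=p}|f|^2\Big)\Big(\sum_{k_S=-p}|g|^2\Big),$$
where we keep only tuples that can contribute to this block. Write $n_1,n_2$ for the values of $N(\kk)$ on the tuples of $f$ and $g$. If $n_1$ is confined to an interval of length $d\ge D_1$, then $\sum|f|^2\les d/(N_1^2D_1)$.

\emph{Case $|p|\gg D_2$.} Then $S$ contains a top leg of $g$, so $N_2\les N_1$ and $N_0\les N_1$. By~\eqref{eq:tot}, $p^2\sum|g|^2\les1/D_2$. If $N_0^2\les N_1(D_1+D_2)$, then
$$\Sigma\les\frac{N_0^2}{N_1D_1D_2}\les\frac1{D_1}+\frac1{D_2}.$$
Otherwise $N_0\gg D_1+D_2$. Either $N_2\les D_1$, or the shared leg is a top leg of both tuples and $|n_1-n_2|\les D_1+D_2$. In both cases every output leg is within $O(D_1+D_2)$ of $0$ or $\pm n_1$. Hence $D_0\les D_1+D_2$, and $n_1$ is confined to an interval of length $O(D_1+D_2)$. This gives the same bound.

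\emph{Case $|p|\les D_2$.} By~\eqref{eq:tot}, $p^2\sum|g|^2\les1/N_2$.
\begin{itemize}
\item If $N_1\sim N_2$, then $\Sigma\les N_0^2/(N_1D_1N_2)\les1/D_1$.
\item If $N_1\gg N_2$, the largest leg of $f$ is the largest output leg and $D_0\les D_1+N_2$. So $\Sigma\les(D_1+N_2)/(D_1N_2)\les1/D_1+1/D_2$.
\item If $N_2\gg N_1$, then in the same way $n_2$ lies in an interval of length $O(D_2+N_1)$. Since $|p|\les\min(N_1,D_2)$,
$$\Sigma\les N_2^2\cdot\frac1{N_1D_1}\cdot\frac{\min(N_1,D_2)(D_2+N_1)}{N_2^2D_2}\les\frac1{D_1}.$$
\end{itemize}
Summing over the types of the output costs only logarithms.\qed

\subsection{Proof of Lemma~\ref{lem:mom}}

Let $F$ have kernel $h$ of type $(N,D)$, with $\|h\|=1$. It is enough to bound second moments, because a supremum of $N^C$ terms costs only $N^\eta$. We have $\mathbb E|X_F|^2\les N\sum|h|^2\les1$. Also $\mathbb E|(X_F)_p|^2\les p^2\sum_{k_1=-p}|h|^2\les1$: use~\eqref{eq:tot} if $|p|\les D$, and $O(1)$ blocks otherwise.

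For $dX_F$ we need the $\ell^2$ operator norm of the matrix $|pq|^{1/2}\partial_{u_p}\partial_{u_q}F$. The entries with $\min(|p|,|q|)\les D$ have expected squared Hilbert--Schmidt norm $\les ND\sum|h|^2\les1$. The other entries vanish unless $||p|-|q||\les D$. The norm of such a band matrix is bounded by a constant times the largest Hilbert--Schmidt norm of its $D\times D$ submatrices. Each of these has second moment $\les\|h\|^2$.

The derivation $Y_\kappa$ multiplies $h$ by $i\pi_\kappa$, where $\pi_\kappa=\sum_{|k_i|\le\kappa}k_i$. This vanishes for $\kappa\ge N(\kk)$ and is always $O(\kappa)$. It is $O(\min(\kappa,D))$ unless $|N(\kk)-\kappa|\les D$. Thus $\sum|h|^2\pi_\kappa^2\les\kappa/N\les1$. It follows that $N\sum|h|^2\pi_\kappa^2\les\kappa$ and $\sum|h|^2\pi_\kappa^2\pi_{\kappa'}^2\les\kappa\kappa'$. These are the three remaining bounds.\qed

\subsection{Proof of Lemma~\ref{lem:c}}

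Each derivative of the cutoffs costs $1/\Lambda\les1/K$, so they do not affect the argument. By symmetry let $j\le k$. Put
$$\Psi(k,y)=\frac{k+y}{\int_0^1\omega'(k+sy)\,ds-|y|^\alpha},\qquad\text{so that}\qquad c(k,j)=-2\,\frac{\Psi(k,j)-\Psi(k,-j)}j .$$
For $|y|\le k/2$ the denominator is $\gtrsim k^\alpha$ by~\eqref{eq:res}. Hence $|\partial_y\Psi|+|y\partial_y^2\Psi|\les k^{-\alpha}$, and a derivative in $k$ gains $1/k$. For $j\le k/2$ write $c=-2\int_{-1}^1\partial_y\Psi(k,sj)\,ds$. This gives the first bounds, as well as $|\partial_k\partial_jc|\les k^{-\alpha-1}j^{-1}$. The limit follows from homogeneity and $\partial_y\Psi(k,0)=(1-\alpha/2)k^{-\alpha}/(1+\alpha)$.

For $j\sim k$ the term with sign $+$ is smooth and homogeneous of degree $-\alpha$. The term with sign $-$ is
$$2\Big(\frac{\omega(k)-\omega(j)}{k-j}-|k-j|^\alpha\Big)^{-1},$$
and the bracket is $\gtrsim K^\alpha$. So $c$ is $C^1$, with gradient $O(K^{-\alpha-1})$, and $|\partial_k\partial_jc|\les K^{-2\alpha}|k-j|^{\alpha-2}$. In both regions the dyadic scale $K$ contributes $O(K^{-a})$ to the sum involving $\gamma$.\qed

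\subsection{Proof of Lemma~\ref{lem:ker}}

The integrands defining $G_4$ and $G_5$ vanish unless $\tau\les N^{1+\alpha}$. So it is enough to bound them for a fixed value of $\tau$, which we call $\la$.

The kernels of $P_3^\la$ and $\la\chi_3^\la$ have the form $f=\zeta(\Omega/\la)\prod\sigma(k_i/\Lambda)$ with $\zeta\in C_c^\infty$. We call such a kernel a \emph{vertex}, and write $f(x,l)$ for its value at $(x,l,-x-l)$. If $l$ is the smallest leg and $|x|\sim K$, then $f$ vanishes unless $K^\alpha|l|\les\la$. Differentiating $\Omega$, we find
\begin{equation}\label{eq:f}
|\partial_x^if|\les K^{-i}\quad(i\le2),\qquad|\partial_x^i\partial_lf|\les K^{-i}(K^{-1}+K^\alpha/\la)\quad(i\le1).
\end{equation}

\paragraph{Four legs.} The kernel of $X_{\chi_3}P_3$ is the symmetrization of a constant times $\la^{-1}p\,f(k_1,k_2)\tilde f(k_3,k_4)$, where $f,\tilde f$ are vertices and $p=k_1+k_2$. A term is $O(N^{-\alpha})$ if $N^\alpha|p|\les\la$. By the support conditions this can fail only when $|p|\sim N$ and each vertex has an external leg $\ll N$.

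So consider legs $x,l,l',-x-l-l'$ with $D\sim\max(|l|,|l'|)\ll N$. The terms with $l$ in $f$ and $l'$ in $\tilde f$ add up to $\la^{-1}$ times
\begin{equation}\label{eq:comm}
(x+l)f(x,l)\tilde f(x+l,l')-(x+l')f(x+l',l)\tilde f(x,l').
\end{equation}
This vanishes unless $N^\alpha D\les\la$. The two products differ by shifts of $x$ of size $O(D)$ in each factor. By~\eqref{eq:f}, the difference is $O(D)$ and its gradient in $(x,l,l')$ is $O(1)$. So these terms satisfy both bounds in (a).

It remains to differentiate the other terms, under the hypothesis of (a). That hypothesis implies $|k_1|\gtrsim D$. If $k_1,k_2$ belong to one vertex, then $\partial_1-\partial_2$ leaves its smallest leg fixed and gains $1/|k_1|$. If they belong to different vertices and we are not in the situation of~\eqref{eq:comm}, then all four legs have size $N$. In that case $\la\gtrsim N^\alpha|p|\gtrsim N^\alpha D$, and the derivative is $O(1/\la)$ by~\eqref{eq:f}. This proves (a).

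\paragraph{Five legs.} The ordinary kernel of $X_{\chi_3}P_4$ or $X_{\chi_4}P_3$ is the symmetrization of
$$\la^{-1}p\,f(k_1,k_2)\,\tilde g(p,k_3,k_4,k_5),\qquad p=k_1+k_2,\quad\tilde g=\tilde\zeta(\Omega/\la)\,g,\quad\tilde\zeta\in C_c^\infty .$$
Let $K$ and $N'$ be the largest frequencies in $f$ and in $\tilde g$. If $N'\ll N$, then $p$ is the smallest leg of $f$, $|p|/\la\les N^{-\alpha}$ and $D\les N'$. The term is then $\lep(ND)^{-\alpha}$.

Let $N'\sim N$. A term is acceptable as soon as $|p|/\la\les D^{-\alpha}$. If $K\ll D$ this holds, because $\la\gtrsim N^aD^2$ by~\eqref{eq:res} and~\eqref{eq:soft}. If $K\gtrsim D$ it holds whenever the smallest leg of $f$ is $\gtrsim\min(|p|,D)$.

We are left with the terms in which a leg $l$, $|l|\ll D$, shares the vertex with a leg of size $K\gtrsim D$. Fix $l$. Label the other four legs $k_1,\dots,k_4$ so that $\{k_1,k_2\},\{k_3,k_4\}$ is the pairing with the smallest sum. The other pair sums are then $\gtrsim D$. We treat the terms in which $l$ is attached to $k_1$ or $k_2$, the other pair being symmetric. Put $m=k_1+k_2+l$. These terms vanish unless
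$$K^\alpha|l|\les\la\quad\text{and}\quad N^a|m|D\les\la .$$
If $|m|\gtrsim K$, the second condition makes each term acceptable. If $|m|\ll K$, the two terms add up to $\la^{-1}$ times
$$(k_1+l)f(k_1,l)\,\tilde g(k_1+l,k_2,k_3,k_4)-(k_1-m)f(k_1-m,l)\,\tilde g(k_1,k_2+l,k_3,k_4).$$
The values of $\Omega$ on the two four-tuples differ by $O(K^a|l||m|)=O(\la|m|/K)$. By (a) and~\eqref{eq:f}, the sum is therefore
$$\lep N^{-\alpha}\la^{-1}\big(|l|+|m|+K|l|/D\big)\les N^{-\alpha}\big(K^{-\alpha}+N^{-a}D^{-1}+K^{-a}D^{-1}\big)\les(ND)^{-\alpha}.$$

The Wick kernel in degree three is obtained by summing over the five-tuples $(\kk,j,-j)$. For $|j|\les N$, their parameter $D$ is $\gtrsim D(\kk)+\operatorname{dist}(|j|,\{0,N(\kk)\})$. For $|j|\gg N$ their type is comparable to $(|j|,N)$. So the sum is
$$\lep N^{-\alpha}\sum_{d\ge0}(D+d)^{-\alpha}+N^{-\alpha}\sum_{j>N}j^{\eta-\alpha}\lep N^{-\alpha}D^{-a}.$$
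There are no tuples of degree one.\qed

\subsection{Proof of Lemma~\ref{lem:count}}

At logarithmic cost we may restrict each leg to an interval of length $n\les J$ contained in a dyadic interval. Let $e_i(x,t)=\sum e^{i(kx+\omega(k)t)}$, summed over the $i$-th interval. By~\eqref{eq:res}, four frequencies from this interval with $k_1+k_2=k_3+k_4$ have resonance $\gtrsim n^a|k_1-k_3||k_1-k_4|$. Majorizing the time cutoff by a function with compactly supported Fourier transform, we get
\begin{equation}\label{eq:L4}
\int_{|t|\le s}\int_\TT|e_i|^4\lep s\big(n^2+s^{-1}n^{1-a}\big)\les sJ^2+J^{1-a}.
\end{equation}
In the same way, the number of tuples is $\les\la\int_{|t|\le1/\la}\int_\TT\prod|e_i|$, where the product is over the legs that are not fixed. With one leg fixed, H\"older's inequality gives the last claim.

If $J\sim N$, the first claim follows by summing over the fixed leg. If $J\ll N$, the number of top legs is even, so there is a top leg and a low leg. Fix the other three. Then $\Omega$ has derivative $\gtrsim N^\alpha$ in the remaining variable, and the first claim follows again.

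For the second claim let $e_1$ correspond to the largest leg. Van der Corput's second derivative test~\cite[Thm.~2.2]{GK} gives $|e_1|\les\min\{J,\ J(sN^a)^{1/2}+(sN^a)^{-1/2}\}$ for $|t|\sim s$. We apply~\eqref{eq:L4} to the other four factors. For $s\le1/\la$ the range $|t|\sim s$ contributes
$$\lep\la J^{2-a}+\la s^{3/2}N^{a/2}J^3+\la s^{1/2}N^{-a/2}J^2\les\la J^{2-a},$$
because $s\les N^{-a}J^{-2/3}$. The range $|t|\le J^{-4}$ contributes $O(\la J)$.\qed

\section{Proof of Proposition~\ref{prop:nf}}\label{app:B}

The bounds below are monomials in the frequency parameters. Their smallness is checked at the ends of the ranges, such as $J=1$ and $J=N$, and always follows from $a>1/6$.

\paragraph{The three kinds of pieces.} Let $Z^\la$ be the resonant part of $P_4^\la$. The monomials of $P_3$, $\chi_3$, $P_4-Z^\la$ and $\chi_4$ contain no pair of opposite legs, so they are already Wick ordered.

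Let $V_3$ denote a piece of $\chi_3^\la$ or $P_3^\la/\la$, of type $(K,L)$. Then $K^\alpha L\les\la$ and
\begin{equation}\label{eq:V3}
\|V_3\|_\flat^2\les K^2L^2\la^{-2}\les K^{-2a}.
\end{equation}

Let $V_4$ denote a piece of $\chi_4^\la$ or $(P_4^\la-Z^\la)/\la$, of type $(K,D)$, restricted further to a dyadic value of $\ell$. Then $K^a\ell D\les\la$. If a partial sum $k_S=p$ is fixed, a block contains $O(D\ell)$ tuples. The exception is the smallest pair sum, for which $|p|\sim\ell$ and there are $O(D^2)$ tuples. Hence
\begin{equation}\label{eq:V4}
\|V_4\|_\flat^2\lep K^{-2a}D^2\ell\la^{-2}\les\min\{K^{-4a}\ell^{-1},\ K^{-3a}D\la^{-1}\}.
\end{equation}

Let $Q$ denote a piece of $P_5^\la$ or $\la\chi_5^\la$, of type $(N,J)$. Call it \emph{active} if $\la\ge\la_*=N^aJ^{2/3}$. The pieces of $\chi_5$ are active. Lemmas~\ref{lem:ker} and~\ref{lem:count} give, with $\bar\la=\max(\la,\la_*)$,
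\begin{equation}\label{eq:Q}
\|Q\|_\flat^2\lep N^{-2a}J^{2-2a},\qquad\|Q\|^2\lep(NJ)^{-2a}\min\{J(1+\bar\la N^{-\alpha}),\ \bar\la J^{-a}\}.
\end{equation}
In degree three the second bound follows from the first, since $Q=0$ unless $\bar\la\gtrsim N^\alpha J$. An inactive piece has $\|Q\|^2\lep N^{-a}J^{2/3-3a}$, which is small.

\paragraph{Proof of (a).} The $\flat$ norms of the pieces of $\chi^\la$ are small by~\eqref{eq:V3}, \eqref{eq:V4} and the bound $\|Q/\la\|_\flat^2\lep N^{-4a}J^{2/3-2a}$ for active $Q$.

For a piece of type $(K,D)$, the absolute sum in (a) is at most $CK$ times the supremum of the kernel, times the number of tuples in one block with one leg fixed. This also holds when $p$ is low, since then $|p|\les D$ and there are $O(K/D)$ blocks. We obtain $KL/\la\les K^{-a}$ for $\chi_3$, and $K^{-a}D\ell/\la\les K^{-2a}$ for $\chi_4$. For $\chi_5$ we obtain
$$N^{-a}J^{-\alpha}(J^2+\la J^{1-a})\la^{-1}\les N^{-2a}J^{1/3-a}+N^{-a},$$
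which also covers degree three. All these quantities are small. Every piece of $\chi^\la$ has largest frequency $K$ with $K^a\les\la\les K^3$, and (a) follows.

\paragraph{Proof of (b).} We sort the brackets in~\eqref{eq:flow} by the largest frequency in their two factors, which is $\gtrsim\la^{1/3}$. We must show that each bracket has small norm. A bracket involving an inactive piece is small by (a) and Lemma~\ref{lem:br}. So all pieces $Q$ below are active. In cases 1--4 we state the bounds for the squared norm given by Lemma~\ref{lem:br}.

\emph{1. $\la X_{V_4}V_4'$}, with types $(K_1,D_1)$, $(K_2,D_2)$ and $K_1\ge K_2$. If $D_1\les K_2$, we get
$$(K_1K_2)^{-3a}\max(D_1,D_2)\les K_1^{-3a}K_2^{1-3a}.$$
If $D_1\gg K_2$, the contracted legs are $\ll D_1$. Then $\la\gtrsim K_1^aD_1^2$ by~\eqref{eq:soft}, and we get
$$K_1^{-2a}D_1^3\,K_2^{-2a}D_2^2\,\la^{-2}\les K_1^{-4a}K_2^{1-2a}.$$

\emph{2. $X_QV_3$.} If $L\ge J$ or $K\gg N$, the factor in Lemma~\ref{lem:br} is $1/J$, and $J\les\min(N,K)$. We get
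$$N^{-2a}J^{1-2a}K^{-2a}\les\max(N,K)^{-2a}J^{1-4a}.$$
Otherwise $K\les N$ and the factor is $1/L$, and we get $\|Q\|^2\min\{K^{-2a},K^{1-a}/\la\}$. Use the last entry of the minimum in~\eqref{eq:Q} if $K\le J$, and the first entry if $K>J$. In both cases the result is $\lep N^{-2a}J^{1-4a}$.

\emph{3. $X_QV_4$.} If $D\le J$, we get $\la N^{-2a}J^{-3a}\cdot K^{-3a}\la^{-1}$. If $D>J$, then $K\gtrsim J$ and we get $N^{-2a}J^{1-2a}K^{-4a}$.

\emph{4. $\la^{-1}X_{Q_1}Q_2$.} By antisymmetry we may assume $J_1\ge J_2$. We get
$$\la^{-2}\cdot\la N_1^{-2a}\cdot N_2^{-2a}J_2^{1-2a}\les N_1^{-2a}N_2^{-3a}J_2^{1/3-2a}.$$

\emph{5. $X_{Z^\la}\chi_4$ and $X_{Z^\la}\chi_5$.} Write $Z^\la=\sum c^\la(k,j)I_kI_j$ with $c^\la$ symmetric. Put $\beta(x,j)=2xc^\la(|x|,j)$ and $\beta(0,j)=0$. For integers $x,y$, with $d=1+\operatorname{dist}(j,\{0,|x|,|y|\})$, we have
\begin{equation}\label{eq:beta}
|\beta(x,j)-\beta(y,j)|\lep d^{-a}\min(1,|x-y|/d).
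\end{equation}
Indeed, Lemma~\ref{lem:ker}(a) gives $|\beta|\lep j^{-a}$. If $d\gg|x-y|$, it also shows that each unit increment of $\beta$ between $x$ and $y$ is $\lep d^{-\alpha}$.

For a piece $h$ of type $(N,J)$,
$$X_{Z^\la}h=i\sum_{\kk,j}h(\kk)\,b(\kk,j)\,I_j\wick{u_\kk},\qquad b(\kk,j)=\sum_i\beta(k_i,j).$$
Compare the low legs with $0$ and, if $J\ll N$, match the top legs in opposite pairs. Let now $d=\operatorname{dist}(j,\{0,N(\kk)\})$. Since $\beta$ is odd, \eqref{eq:beta} gives
\begin{equation}\label{eq:b}
\sum_j|b|\lep J^{1-a},\qquad\sum_{j\les N}|b|^2\,\frac{J+d}J\lep J^{2/3},\qquad|b|\lep Jj^{-\alpha}\quad(j\gg N).
\end{equation}
In degree four we may instead match the legs according to the smallest pair sum. This replaces $J$ by $\ell$ in the first and last bounds. If $\kk$ has $n_\pm$ legs equal to $\pm j$, then
$$I_j\wick{u_\kk}=\wick{I_ju_\kk}+(1+n_++n_-)\wick{u_\kk}+n_+n_-\wick{u_\kk/I_j}.$$

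For $j\les N$, the first term produces tuples with parameter $D\les J+d$. It therefore multiplies $\|h\|^2$ by at most the middle sum in~\eqref{eq:b}. For $j\sim K\gg N$ the output has type comparable to $(K,N)$, and~\eqref{eq:tot} gives the factor $K^{-2a}J\les(N/K)^{2a}J^{2/3}$. The second term multiplies $\|h\|^2$ by $J^{2-2a}$, or by $\ell^{2-2a}$ in degree four, again with a gain $(N/K)^{2a}$ for $j\sim K\gg N$. So for $\chi_4$ and $\chi_5$ the squared norms are bounded respectively by
$$N^{-4a}\big(J^{2/3}+\ell^{1-2a}\big)\qquad\text{and}\qquad\frac{N^{-2a}J^{-3a}}{\la}\big(J^{2/3}+J^{2-2a}\big)\les N^{-3a}\big(1+J^{4/3-5a}\big).$$
Both are small.

The third term occurs only in degree five. The summation at the end of the proof of Lemma~\ref{lem:ker} bounds its kernel, on three-tuples of type $(N',J')$, by $\la^{-1}N'^{-\alpha}J'^{-a}$. Here $N'^\alpha J'\les\la$, so its squared norm is $\lep J'^2\la^{-2}\les\la^{-1}\les N^{-a}$. This proves (b).

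\paragraph{Proof of (c).} By~\eqref{eq:res}, $P_3^\la$, $P_4^\la-Z^\la$ and the active pieces of $P_5^\la$ involve only modes $\les\la^{1/a}$. The inactive pieces are small. It remains to compare $Z^\la$ with $Z$.

On a resonant quartic monomial the two vertices in $X_{\chi_3}P_3$ have opposite values of $\Omega$. If $|\Omega|\ge2\la$, then
$$\int_\la^\infty\theta(\Omega/\tau)\,\partial_\tau\theta(\Omega/\tau)\,d\tau=\frac12 .$$
So each ordered pair $k_1\ne k_2$ with $p=k_1+k_2\ne0$ contributes $p\,I_{k_1}I_{k_2}/(\omega(k_1)+\omega(k_2)-\omega(p))$ to $Z^\la$, times the cutoffs. Thus $c^\la(k,j)=c_\Lambda(k,j)$ if $k\ne j$ and $\max(k,j)\ge C\la$. The diagonal terms have the form $O(k^{\eta-\alpha})I_k^2$, and their pieces have norm $\lep K^{-a}$. This proves (c).

Finally, each cutoff factor $\sigma(k/\Lambda)$ equals $1$ for large $\Lambda$. The only sums over unbounded frequencies in the coefficients are the contractions in Lemma~\ref{lem:ker}(b), and they converge by domination. This proves the last assertion.\qed

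\begin{thebibliography}{99}\small
\bibitem{AF} L. Ambrosio, A. Figalli, On flows associated to Sobolev vector fields in Wiener spaces: an approach \`a la DiPerna--Lions, \emph{J. Funct. Anal.} 256 (2009).
\bibitem{BIT} A. Babin, A. Ilyin, E. Titi, On the regularization mechanism for the periodic Korteweg--de Vries equation, \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{Bou} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Comm. Math. Phys.} 166 (1994).
\bibitem{CGLLO} K. Chouk, M. Gubinelli, G. Li, J. Li, T. Oh, Nonlinear PDEs with modulated dispersion II: Korteweg--de Vries equation, arXiv:1406.7675.
\bibitem{Cru} A. B. Cruzeiro, \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires, \emph{J. Funct. Anal.} 54 (1983).
\bibitem{GKT} P. G\'erard, T. Kappeler, P. Topalov, Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\TT,\RR)$ and qualitative properties of its solutions, \emph{Acta Math.} 231 (2023).
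\bibitem{GW} S. G\l azek, K. Wilson, Renormalization of Hamiltonians, \emph{Phys. Rev. D} 48 (1993).
\bibitem{GK} S. W. Graham, G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.
\bibitem{Gub} M. Gubinelli, Rough solutions for the periodic Korteweg--de Vries equation, \emph{Commun. Pure Appl. Anal.} 11 (2012).
\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.
\bibitem{KT} T. Kappeler, P. Topalov, Global wellposedness of KdV in $H^{-1}(\TT,\RR)$, \emph{Duke Math. J.} 135 (2006).
\bibitem{KMV} R. Killip, J. Murphy, M. Visan, Invariance of white noise for KdV on the line, \emph{Invent. Math.} 222 (2020).
\bibitem{MV} L. Molinet, S. Vento, Improvement of the energy method for strongly nonresonant dispersive equations and applications, \emph{Anal. PDE} 8 (2015).
\bibitem{Oh} T. Oh, Invariance of the white noise for KdV, \emph{Comm. Math. Phys.} 292 (2009).
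\bibitem{OQV} T. Oh, J. Quastel, B. Valk\'o, Interpolation of Gibbs measures with white noise for Hamiltonian PDE, arXiv:1005.3957.
\bibitem{OTW} T. Oh, N. Tzvetkov, Y. Wang, Solving the 4NLS with white noise initial data, arXiv:1902.06169.
\bibitem{QV} J. Quastel, B. Valk\'o, KdV preserves white noise, \emph{Comm. Math. Phys.} 277 (2008).
\bibitem{Sch} R. Schippa, Local and global well-posedness of dispersion generalized Benjamin--Ono equations on the circle, arXiv:1906.01956.
\bibitem{Tre} D. Treschev, Continuous averaging in dynamical systems, arXiv:math/0304459; Normalization flow, arXiv:2303.02992.
\bibitem{Weg} F. Wegner, Flow-equations for Hamiltonians, \emph{Ann. Physik} 3 (1994).
\end{thebibliography}

\end{document}
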